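\documentclass[12pt]{amsart}
\usepackage{amssymb, a4wide, hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cc}{\mathfrak{c}}
\renewcommand{\P}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bs}{\backslash}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\sprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\triv}{\mathbf{1}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}
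\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\inv}{\operatorname{inv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[On period integrals for definite quaternionic unitary groups]{On period integrals for definite quaternionic unitary groups and central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a formula of Gross--Waldspurger type for $\GL_{2n}$. Let $\pi$ be a cuspidal representation of symplectic type and of sufficiently regular weight. We show that $L(\pi,m+\frac12)\ne0$ if and only if $\pi$ transfers to a representation of a definite quaternionic unitary group $\UU_{m+2n}(D)$ with a non-zero period over $\UU_{m+n}(D)\times\UU_n(D)$. When the central value of $\pi$ is non-zero we also express the square of the period as an Euler product. The proof compares two relative trace formulas. It carries periods of residual representations of split symplectic groups over to groups that have no Eisenstein series.
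\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a spherical subgroup of a reductive group $G$ over a number field $F$, and let $\A$ be the adele ring of $F$. Sakellaridis and Venkatesh \cite{SV} predict, for a large class of such pairs, that the period
\[
\P_H(\phi)=\int_{H(F)\bs H(\A)}\phi(h)\,dh
\]
singles out a functorial transfer and that its square is an Euler product. The prediction applies to inner forms as well, and it is especially concrete for forms that are compact at infinity, where the period is a finite sum. The model is Waldspurger's formula for $\GL_2$, in the shape that Gross gave it for definite quaternion algebras \cite{Gr}. In this work we prove a formula of this kind for $\GL_{2n}$.

We first recall the split case. Write $\Sp_k$ for the symplectic group of rank $k$, fix $n\ge1$ and $m\ge0$, and set
\[
N=m+2n,\qquad G=\Sp_N,\qquad H=\Sp_{m+n}\times\Sp_n.
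\]
Let $\pi$ be a unitary cuspidal representation of $\GL_{2n}(\A)$ of \emph{symplectic type}, which means that $L(\pi,\wedge^2,s)$ has a pole at $s=1$. If $\pi_v$ is unramified with Satake parameters $\alpha_1,\dots,\alpha_{2n}$, let $\psi_{\pi,v}$ be the semisimple class in $\SO_{2N+1}(\C)$ with eigenvalues
\begin{equation}\label{eq satake}
\alpha_iq_v^{\pm1/2}\quad(1\le i\le 2n),\qquad q_v^j\quad(-m\le j\le m).
\end{equation}
Cusp forms on $G$ have no $H$-period \cite{AGR}. For $m=0$ and $L(\pi,\frac12)\ne0$, Ginzburg, Rallis and Soudry \cite{GRS} found a residual representation with the parameters \eqref{eq satake} and a non-zero period. Lapid and Offen \cite{LO} studied the whole distinguished spectrum in that case. Under the same hypothesis on $\pi$, Friedberg, Ginzburg and Offen \cite{FGO} constructed such a residual representation $\E^m(\pi)$ for every $m$, and showed that a regularization of $\P_H$ is non-zero on it.

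All of these arguments compute the period from the constant terms of an Eisenstein series, so they give no information about anisotropic forms of $G$. Those forms are our subject.

Let $D$ be a quaternion algebra over $F$. Let $R=R_\infty\sqcup R_f$ be its set of ramified places, divided into real and finite ones, and assume that $R_\infty$ is not empty. Set $\UU_k(D)=\{g\in\GL_k(D):{}^t\bar gg=1\}$ and
\[
G'=\UU_N(D),\qquad H'=\UU_{m+n}(D)\times\UU_n(D).
\]
The pair $(G',H')$ is an anisotropic inner form of $(G,H)$. For $v\in R_f$ the group $G'(F_v)$ has a Levi subgroup $(D_v^*)^n\times\UU_m(D_v)$. For characters $\chi=(\chi_1,\dots,\chi_n)$ of $F_v^*$ let $I'(\chi)$ be the representation parabolically induced from $\chi_1\circ\Nrd\otimes\dots\otimes\chi_n\circ\Nrd\otimes\triv$.

Suppose that $\pi$ is unramified at $R_f$. By a \emph{transfer} of $\pi$ we mean an irreducible automorphic subrepresentation $\Pi$ of $L^2(G'(F)\bs G'(\A))$ such that
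\begin{itemize}
\item $\Pi_v$ has Satake parameter $\psi_{\pi,v}$ for almost all $v$, and
\item for $v\in R_f$, $\Pi_v$ is a quotient of $I'(\chi)$ for some $\chi$ such that $\pi_v$ is induced from $\chi_1,\chi_1^{-1},\dots,\chi_n,\chi_n^{-1}$.
\end{itemize}
Call a representation of $\GL_{2n}(\R)$ \emph{$m$-regular} if it is induced from discrete series representations of $\operatorname{PGL}_2(\R)$ of weights $k_1,\dots,k_n$ with
\[
k_i-k_{i+1}\ge4,\qquad k_n\ge 2m+4.
\]

\begin{theorem}\label{thm main}
Let $\pi$ be of symplectic type and unramified at $R_f$. The following are equivalent.
\begin{enumerate}
\item There is a transfer of $\pi$ on which $\P_{H'}$ is not identically zero.
\item The representation $\pi_v$ is $m$-regular for every $v\in R_\infty$, and $L(\pi,m+\frac12)\ne0$.
\end{enumerate}
\end{theorem}

For $m=0$ this is a criterion for the non-vanishing of the central value. For $m\ge1$ the $L$-value is never zero, and the hypothesis $L(\pi,\frac12)\ne0$ of \cite{FGO} is not needed. Our second result is the period formula. Let $S_0$ consist of $R$, the archimedean places, the places above $2$ and the places ramified over $\Q$.

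\begin{theorem}\label{thm formula}
Assume that the conditions of Theorem \ref{thm main} hold and that $L(\pi,\frac12)\neq0$. Let $S\supseteq S_0$ be a finite set of places outside which $\pi$ is unramified. There is a transfer $\Pi$ of $\pi$, with $\Pi_v\simeq\E^m(\pi)_v$ for all $v\notin R$, such that for every non-zero $\phi=\otimes_v\phi_v\in\Pi$ that is unramified outside $S$,
\[
\frac{\abs{\P_{H'}(\phi)}^2}{\|\phi\|^2}=c_S\,
\frac{L^S(\pi,m+\frac12)\,L^S(\pi,m+\frac32)\,L^S(\pi,\wedge^2,2)}{L^S(\pi,\Sym^2,1)}
\prod_{v\in S}\frac{\abs{\ell_v(\phi_v)}^2}{\|\phi_v\|^2}.
\]
Here $c_S>0$ is independent of $\pi$, and $\ell_v$ is a non-zero $H'(F_v)$-invariant linear form that depends only on the local representations $\pi_v$ and $\Pi_v$.
\end{theorem}

For example, let $F=\Q$ and $m=0$, and suppose that $\pi_\infty$ is $0$-regular. We may take $D$ ramified at $\infty$ and at any one prime where $\pi$ is unramified. The central value of $\pi$ is then governed by a finite sum of values of an algebraic modular form. No auxiliary quadratic field, and no second central value, intervenes.

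For $n=1$ and $m=0$ the pair is isogenous to a form of $(\SO_5,\SO_4)$ and $\Pi$ is a Saito--Kurokawa representation. Periods in that setting are accessible through the theta correspondence \cite{GG,Qiu}. We know of no earlier result of this kind for $n\ge2$. When $R_f$ is empty, Ta\"{\i}bi's multiplicity formula \cite{Tai} describes the regular algebraic spectrum of $G'$, but it does not address periods. We do not use the endoscopic classification.

Our results do not give the full conjecture of \cite{SV} for these spaces. We do not compare the forms $\ell_v$ with the local Plancherel densities, we require $\pi$ to be cuspidal and unramified at $R_f$, and for $m\ge1$ with $L(\pi,\frac12)=0$ we prove non-vanishing but no formula.

The proof follows the plan of Jacquet's proof of Waldspurger's theorem \cite{Jac}. We compare inner products of theta series attached to $H\bs G$ and to $H'\bs G'$. The regular stabilizers are semisimple and simply connected, so the geometric sides agree as soon as the test functions have regular support at $R$. Li and Liu \cite{LL} use the same feature in their geometric comparison for symplectic periods on unitary groups. Two obstacles arise on the spectral side.
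\begin{itemize}
\item The theta series on $G$ are not square-integrable in general, and no cuspidality condition can help since they are orthogonal to all cusp forms. We show that a single Hecke operator removes the divergent terms and preserves the parameters \eqref{eq satake}. This device comes from the regularized Siegel--Weil formula \cite{KR,Ich}.
\item A relative character may be supported on the singular set, and it is then invisible to our test functions. We exclude this at $R_f$ by computing asymptotics. At $R_\infty$ we run the comparison backwards over a real quadratic field, starting from the compact group.
\end{itemize}

Section \ref{sec notation} fixes notation. In Section \ref{sec sq} we prove square integrability, and in Section \ref{sec res} we compute the part of the theta series attached to $\pi$. Section \ref{sec rtf} contains the comparison and Section \ref{sec local} the analysis at finite places. The two theorems are proved in Section \ref{sec periods}.

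\section{Notation and preliminaries}\label{sec notation}

We write $[G]=G(F)\bs G(\A)$. For a standard parabolic subgroup $P=M\ltimes U$ of $G$, the symbols $A_M$, $\rho_P$ and $\delta_P$ have their usual meaning, $\Delta_0^P$ is the set of simple roots of $M$, and $\mathbf H$ is the Harish-Chandra map attached to the standard maximal compact subgroup $K=\prod K_v$. Induction and Jacquet functors are normalized, and induction is written with $\times$ and $\rtimes$. Automorphic forms are smooth but need not be $K$-finite.

\subsection{The symmetric spaces}
The group $G'$ is the isometry group of the Hermitian $D$-module $W=D^N$. The same description with $D$ replaced by $M_2(F)$ gives $G$, and we use it to treat both groups at once. Over a local field or a number field, a Hermitian module over a quaternion algebra is determined by its rank and its signatures at the ramified real places.

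Let $X\subseteq G$ and $X'\subseteq G'$ be the sets of involutions whose $(-1)$-eigenspace has rank $n$. In $G$ this means dimension $2n$ in the standard representation. The action is $x\cdot g=g^{-1}xg$, and a subscript $x$ denotes a stabilizer. By Witt's theorem $X=H\bs G$ and $X'=H'\bs G'$, also on $F$-points and $F_v$-points. For $v\notin R$ we identify $(G',X')$ with $(G,X)$ over $F_v$, using a maximal order of $D$ at finite places. We use Tamagawa measures, and local measures given by rational invariant volume forms that correspond under the inner twisting.

Let $\sigma$ be an irreducible unitary representation of either group, local or adelic. Let $\ell$ be a continuous linear form on its smooth vectors, invariant under the stabilizer of a base point $x_0$. For a test function $\Phi$ on the symmetric space define $\ell^*\Phi\in\sigma$ by
\[
\sprod{\varphi}{\ell^*\Phi}=\int\overline{\Phi(x_0\cdot g)}\,\ell(\sigma(g)\varphi)\,dg .
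\]
Every continuous equivariant map from test functions to $\sigma$ has this form. A \emph{relative character} of $\sigma$ is a form $J_{\ell,\ell'}(\Phi_1,\Phi_2)=\sprod{\ell^*\Phi_1}{\ell'^*\Phi_2}$. We regard sesquilinear forms also as distributions on $X\times X$, evaluated at $\Phi_1\otimes\bar\Phi_2$.

\subsection{Theta series and Hecke algebras}
For $\Phi\in C_c^\infty(X(\A))$ set
\[
\Theta_\Phi(g)=\sum_{x\in X(F)}\Phi(x\cdot g),
\]
and define $\Theta'_\Phi$ on $G'$ in the same way. By unfolding, the projection of $\Theta'_\Phi$ to an irreducible $\Pi\subseteq L^2([G'])$ is $(\P_{H'}|_\Pi)^*\Phi$.

The letter $S$ denotes a finite set of places containing $S_0$. Once $S$ is fixed, test functions are taken to be the characteristic function of $X(\oo_v)$ at every $v\notin S$. Let $\HH^S$ be the spherical Hecke algebra outside $S$. For a character $\psi$ of $\HH^S$ let $p_\psi$ be the orthogonal projection to the $\psi$-eigenspace in $L^2([G])^{K^S}$ or $L^2([G'])^{K^S}$. If $\pi$ is unramified outside $S$ then \eqref{eq satake} defines a character $\psi_\pi$.

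For $w\notin S$ let $z_w$ be the Hecke operator at $w$ with Satake transform
\[
s\mapsto\det(q_w^{m+1}-s),\qquad s\in\SO_{2N+1}(\C).
\]
Since $q_w^{-1/2}<\abs{\alpha_i}<q_w^{1/2}$ by \cite{JS}, we have $\psi_\pi(z_w)\ne0$.

\subsection{Periods of cusp forms}\label{ss known}
We use the following known results.
\begin{enumerate}
\item[(V1)] Cusp forms on $\Sp_{a+b}$, $a+b\ge1$, have zero period over $\Sp_a\times\Sp_b$ \cite{AGR}.
\item[(V2)] Cusp forms on $\GL_k$, $k\ge2$, have zero symplectic period \cite{JR1}. They have zero period over $\GL_p\times\GL_{k-p}$ against any character if $k\neq2p$ \cite{FJ}.
\end{enumerate}
For $\varphi$ in a cuspidal representation $\pi$ of $\GL_{2n}(\A)$ let
\[
Z(\varphi,s)=\int\varphi(\operatorname{diag}(h_1,h_2))\abs{\det h_1/\det h_2}^{s-1/2}dh_1\,dh_2,
\]
the integral being over the part of $[\GL_n\times\GL_n]$ where $\abs{\det h_1h_2}=1$. We normalize central characters to be trivial on $A_{\GL_{2n}}$.
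\begin{enumerate}
\item[(V3)] The form $Z(\cdot,s)$ is zero unless $\pi$ is of symplectic type. In that case it equals $L(\pi,s)\prod_vZ_v(\cdot,s)$. For every $s$ the local form $Z_v(\cdot,s)$ is non-zero, is determined up to a scalar by $\pi_v$, and is non-zero on the spherical vector if there is one \cite{FJ,JR2,AGJ}.
\end{enumerate}
The form $Z_v$ is defined for any generic representation with a Shalika model. Recall also that $L(\pi,s)\ne0$ for $\Re s\ge1$.

\section{Square integrability of theta series}\label{sec sq}

Let $P_k=M_k\ltimes U_k$ be the maximal parabolic subgroup of $G$ with $M_k=\GL_k\times\Sp_{N-k}$, and let $\varpi_k=(1^{(k)},0^{(N-k)})$. For $x\in X\cap M_k$ let $k_1$ and $k_2$ be the multiplicities of $-1$ and $1$ in the $\GL_k$-component of $x$. The other component has centralizer $\Sp_{m+n-k_2}\times\Sp_{n-k_1}$, and the difference of these two ranks is
\[
m_k(x)=m+k_1-k_2.
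\]
For $P=M\ltimes U\subseteq P_k$ and $x\in X\cap M$ let $\epsilon_{P,x}$ be the restriction of $\rho_P-2\rho_{P_x}$ to $A_M$. Then
\begin{equation}\label{eq exponent}
\begin{split}
\sprod{\epsilon_{P,x}}{\varpi_k}&=\tfrac12k(2N-k+1)-k_1(2n-k_1+1)-k_2(2m+2n-k_2+1)\\
&=\tfrac12\big(m_k(x)^2-m^2-k\big).
\end{split}
\end{equation}
This is negative when $\abs{m_k(x)}\le m$. The operator $z_w$ removes the other terms.

\begin{lemma}\label{lem kill}
Let $w\notin S_0$, let $\Phi\in C_c^\infty(X(F_w))^{K_w}$ and let $x\in(X\cap M_k)(F_w)$ satisfy $\abs{m_k(x)}>m$. Then
\[
\int_{U_{k,x}(F_w)\bs U_k(F_w)}(z_w\Phi)(x\cdot ug)\,du=0,\qquad g\in G(F_w).
\]
\end{lemma}
\begin{proof}
We claim that if $0\le j\le b-a$, then the Hecke operator $\det(q_w^j-s)$ of $\Sp_{a+b}$ annihilates the spherical test functions on $(\Sp_a\times\Sp_b)\bs\Sp_{a+b}$. The Weil representation of $\Sp_{a+b}\times\operatorname{O}(2a,2a)$ acts on Schwartz functions of $2a$ vectors. Restricting to symplectic frames and integrating over $\Sp_a$ maps it onto the space of test functions. By a theorem of Howe \cite[Chapter 5]{MVW}, its $\Sp_{a+b}(\oo_w)$-fixed vectors are generated under $\operatorname{O}(2a,2a)$ by the characteristic function of the standard lattice. By \cite{Ral}, a Hecke operator kills this function if its Satake transform vanishes on the classes $s'\oplus\operatorname{diag}(q_w^{b-a},\dots,q_w^{a-b})$ with $s'\in\SO_{4a}(\C)$. The claim follows.

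The integral in the lemma, formed with $\Phi$ in place of $z_w\Phi$, is left $U_k$-invariant and right $K_w$-invariant in $g$. Hence $z_w$ acts on its restriction to $M_k$ through the Hecke algebra of $M_k$. The image of $z_w$ in that algebra is divisible by the operator $\det(q_w^{m+1}-s)$ of $\Sp_{N-k}$. In the symplectic variable our function is a spherical test function as in the claim, with $b-a=\abs{m_k(x)}\ge m+1$.
\end{proof}

\begin{proposition}\label{prop L2}
For $w\notin S$ the function $\Theta_{z_w\Phi}$ lies in $L^2([G])$ and depends continuously on $\Phi$.
\end{proposition}
\begin{proof}
For a standard parabolic subgroup $P=M\ltimes U$ set
\[
\Theta^P(g)=\sum_{x\in(X\cap M)(F)}\int_{U_x(\A)\bs U(\A)}(z_w\Phi)(x\cdot ug)\,du .
\]
These functions have uniform moderate growth, and $\Theta^G=\Theta_{z_w\Phi}$. The term indexed by $x$ transforms on the left under $A_M$ with exponent $\rho_P+\epsilon_{P,x}$. By Lemma \ref{lem kill} and integration in stages, it vanishes unless $\abs{m_k(x)}\le m$ for all $k$ with $P\subseteq P_k$. By \eqref{eq exponent}, every surviving term satisfies
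\begin{equation}\label{eq negative}
\sprod{\epsilon_{P,x}}{\varpi_k}<0\quad\text{whenever }P\subseteq P_k.
\end{equation}

Let $Q\subseteq Q'$ with $\Delta_0^{Q'}=\Delta_0^Q\sqcup\{\alpha\}$. Suppose that $g$ lies in a Siegel set relative to $Q'$ and that $\sprod{\alpha}{\mathbf H(g)}$ is large. Since $z_w\Phi$ has compact support, reduction theory shows that only elements $x\in Q(F)$ contribute to $\Theta^{Q'}(g)$; compare \cite[\S7]{Ar1}. Every involution in $Q(F)$ is conjugate under the unipotent radical to its Levi component. It follows that at such $g$ the constant term of $\Theta^{Q'}$ along $Q$ is $\Theta^Q$.

Now set
\[
s^P=\sum_{Q\subseteq P}(-1)^{\abs{\Delta_0^P\setminus\Delta_0^Q}}\Theta^Q,\qquad\text{so that}\qquad\Theta^G=\sum_Ps^P.
\]
For $g$ in a Siegel set of $M(\A)^1K$, choose $\alpha\in\Delta_0^P$ with $\sprod{\alpha}{\mathbf H(g)}$ maximal and group the terms of $s^P$ in pairs $Q\subseteq Q'$ as above. Approximation by the constant term \cite[I.2.10]{MW} shows that $s^P$ is rapidly decreasing on this set. The same holds for its left translates by $A_M$, and hence for each of its finitely many $A_M$-eigencomponents. The exponents of these components are restrictions of exponents of the $\Theta^Q$, so they satisfy \eqref{eq negative}. Therefore each $s^P$ is square-integrable on a Siegel set of $G$. Continuity follows from the closed graph theorem.
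\end{proof}

\section{Construction of residual representations}\label{sec res}

\subsection{Cuspidal data}
Let $L^2([G])=\widehat\bigoplus_\XX L^2_\XX$ be the decomposition according to cuspidal data \cite[II.2.4]{MW}, and let $\Theta_\XX$ be the component of $\Theta_{z_w\Phi}$ in $L^2_\XX$. For $\pi$ of symplectic type let $\XX(\pi)$ be the datum of $(\GL_{2n}\times\GL_1^m,\pi\otimes\triv)$.

\begin{lemma}\label{lem data}
Let $\XX$ have Levi subgroup $M=\GL_{d_1}\times\dots\times\GL_{d_t}\times\Sp_r$, and suppose that $\Theta_\XX\ne0$. Then $r=0$. If moreover $d_i\ge2n$ for some $i$, then $\XX=\XX(\pi)$ for some $\pi$ of symplectic type.
\end{lemma}
\begin{proof}
Let $\theta_f$ be a pseudo-Eisenstein series attached to $P=M\ltimes U$ and $\XX$. For any test function $\Phi$ we have the absolutely convergent expansion
\begin{equation}\label{eq unfold}
\sprod{\Theta_\Phi}{\theta_f}=\sum_{x\in X(F)/P(F)}\int_{P_x(F)\bs G(\A)}\Phi(x\cdot g)\overline{f(g)}\,dg.
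\end{equation}
We recall the description of the orbits from \cite[\S3]{LO}; see also \cite[\S3]{Off} and \cite[\S8]{FGO}. If an orbit has no representative that normalizes $M$, then the unipotent radical of $P_x$ projects onto that of a proper parabolic subgroup of $M$. Its term then vanishes by cuspidality. If $x$ normalizes $M$, then $M_x$ is the product of a subgroup $\Sp_a\times\Sp_{r-a}$ of $\Sp_r$ and of factors of three kinds:
\begin{enumerate}
\item[(a)] a copy of $\GL_d$ embedded diagonally in two blocks;
\item[(b)] a symplectic group in one block;
\item[(c)] a group $\GL_p\times\GL_{d-p}$ in one block, on which $x$ has the eigenvalue $-1$ with multiplicity $p$.
\end{enumerate}
By (V1) we must have $r=0$. A factor of type (a) contributes $2d$ to the dimension $2n$ of the $(-1)$-eigenspace of $x$, and a factor of type (c) contributes $2p$. If $d_i\ge2n$, the $i$th block therefore cannot be of type (a). By (V2) it is of type (c) with $d_i=2p$. Hence $d_i=2n$ and $x$ is the identity on all the other blocks. By (V2) these blocks have size one, and their characters must be trivial. The last assertion now follows from (V3).
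\end{proof}

\subsection{The component attached to $\pi$}\label{ss component}
Let $\pi$ be of symplectic type and unramified outside $S$. For $0\le j\le m$ let $Q_j$ be the standard parabolic subgroup with Levi subgroup $\GL_1^j\times\GL_{2n}\times\GL_1^{m-j}$. Let $I_j(\lambda)$ be the representation induced from $\triv\otimes\pi\otimes\triv$ with parameter $\lambda$.

The proof of Lemma \ref{lem data} shows that for $P=Q_j$ and $\XX=\XX(\pi)$ just one orbit contributes to \eqref{eq unfold}. It contains a diagonal element $x_j$. By \eqref{eq exponent},
\[
\lambda_j:=-\epsilon_{Q_j,x_j}=(m,\dots,m-j+1,(\tfrac12)^{(2n)},m-j,\dots,1).
\]
On the two factors $\GL_n$ of the stabilizer, $2\rho_{Q_{j,x_j}}-\rho_{Q_j}$ equals $\frac12\pm(m-j)$. Ordering these factors suitably, we see that
\[
\LL_j(\xi)=\int_{K\cap G_{x_j}(\A)}Z(\xi(k),m-j+\tfrac12)\,dk
\]
is a $G_{x_j}(\A)$-invariant form on $I_j(\lambda_j)$. Define $C_j(\Phi)\in I_j(-\lambda_j)$ by
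\[
\sprod{C_j(\Phi)}{\xi}=\int_{G_{x_j}(\A)\bs G(\A)}\Phi(x_j\cdot g)\overline{\LL_j(g\xi)}\,dg,\qquad\xi\in I_j(\lambda_j).
\]
With compatible measures, the Iwasawa decomposition of $G_{x_j}(\A)$ turns \eqref{eq unfold} into
\begin{equation}\label{eq closed}
\sprod{\Theta_\Phi}{\theta_f}=\sprod{C_j(\Phi)}{f[\lambda_j]},
\end{equation}
where $f[\lambda]\in I_j(\lambda)$ is the Mellin transform of $f$. By (V3),
\begin{equation}\label{eq factor}
C_j=L(\pi,m-j+\tfrac12)\otimes_vC_{j,v}.
\end{equation}
The map $C_{j,v}$ is determined up to a scalar by $\pi_v$. It is non-zero, because restriction of sections to a closed orbit is surjective. For $v\notin S$ it is non-zero on the characteristic function of $X(\oo_v)$.

Let $\VV$ be the space of automorphic forms whose cuspidal component along $Q_j$ lies in $I_j(-\lambda_j)$ for each $j$, and whose other cuspidal components vanish.

\begin{lemma}\label{lem inj}
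The constant term along $Q_0$ is injective on $\VV$.
\end{lemma}
\begin{proof}
Suppose that $\phi\in\VV$ has zero constant term along $Q_j$ for some $j<m$. Consider its constant term along the parabolic subgroup with Levi subgroup $\GL_1^j\times\GL_{2n+1}\times\GL_1^{m-j-1}$, as a function on $\GL_{2n+1}$. Its only cuspidal exponent is $(j-m,(-\frac12)^{(2n)})$. As $j-m<-\frac12$, it is square-integrable modulo the center \cite[I.4.11]{MW}. The discrete spectrum of $\GL_{2n+1}$ has no cuspidal support on blocks of unequal sizes \cite{MW89}. Hence the constant term of $\phi$ along $Q_{j+1}$ is zero. If the constant term along $Q_0$ vanishes, then so do all cuspidal components, and $\phi=0$.
\end{proof}

\begin{proposition}\label{prop res}
Set $E(\Phi)=\psi_\pi(z_w)^{-1}p_{\psi_\pi}\Theta_{z_w\Phi}$. Then $E(\Phi)$ is a square-integrable form in $\VV$, and its constant term along $Q_j$ is $C_j(\Phi)$. In particular it is independent of $S$ and $w$. The image $V(\pi)$ of $E$ is non-zero if and only if $L(\pi,m+\frac12)\ne0$. In that case $V(\pi)\simeq\otimes_vV_v$, where $V_v$ is the image of $C_{0,v}$, and each $V_v$ is semisimple.
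\end{proposition}
\begin{proof}
An $\HH^S$-eigenvector in $L^2([G])$ lies in the discrete spectrum. If $p_{\psi_\pi}\Theta_\XX\ne0$, then $\psi_\pi$ is therefore the eigensystem of a representation induced from a twist of $\XX$. We have $r=0$ by Lemma \ref{lem data}, so the classification theorem of \cite{JS} gives $\XX=\XX(\pi)$.

Conversely, \eqref{eq closed} shows that $\Theta_{\XX(\pi)}$ is an eigenvector of $\HH^S$ with eigenvalue $\psi_\pi$, and also an eigenvector of the center of the enveloping algebra. It is thus an automorphic form, and \eqref{eq closed} gives its cuspidal components. The remaining assertions follow from Lemma \ref{lem inj}, from \eqref{eq factor} and from the unitarity of $V(\pi)$.
\end{proof}

\subsection{Local components}
Let $v$ be finite. Call a tuple $\chi=(\chi_1,\dots,\chi_n)$ of characters of $F_v^*$ \emph{small} if each $\chi_i$ is unramified and $\abs{\Re\chi_i}<\frac12$. Set
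\[
I(\chi)=\chi_1\circ\det{}_2\times\dots\times\chi_n\circ\det{}_2\rtimes\triv_{\Sp_m}.
\]
If $\pi_v$ is unramified then $\pi_v=\chi_1\times\chi_1^{-1}\times\dots\times\chi_n\times\chi_n^{-1}$ with $\chi$ small, since $\pi_v$ is self-dual with trivial central character.

\begin{lemma}\label{lem Vv}
Assume that $V(\pi)\ne0$. If $v$ is real and $\pi_v$ is $m$-regular, or if $v$ is finite and $\pi_v$ is unramified, then $V_v$ is irreducible. In the second case it is a quotient of $I(\chi)$ for some $\chi$ attached to $\pi_v$ as above.
\end{lemma}
\begin{proof}
For $1\le j\le m$ the representation $\pi_v\abs{\det}^{-1/2}\times\abs{\cdot}^{-j}$ is irreducible. In the unramified case no exponent of the first factor is an integer. In the real case $-j$ lies between the two entries $-\frac12\pm\frac{k_i-1}2$ of the infinitesimal character of each discrete series, and we apply Speh's criterion \cite{Moe}. Hence $I_0(-\lambda_0)_v\simeq I_m(-\lambda_m)_v$. Since $I_m(\lambda_m)_v$ is a standard module, its Langlands quotient is the only irreducible subrepresentation of $I_m(-\lambda_m)_v$. It must be $V_v$.

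In the unramified case arrange that $\Re\chi_1\ge\dots\ge\Re\chi_k>0$ and that the other $\chi_i$ are unitary. Let $\sigma$ be the spherical summand of the unitary representation $I(\chi_{k+1},\dots,\chi_n)$. Then $I(\chi)$ surjects onto $\tau\rtimes\sigma$, where $\tau=\chi_1\circ\det_2\times\dots\times\chi_k\circ\det_2$. The segments of $\tau$ are unlinked, so $\tau$ is irreducible and spherical. Writing $\tau$ and $\sigma$ as Langlands quotients, we find that $\tau\rtimes\sigma$ is a quotient of the principal series induced from
\[
(\chi_i\abs{\cdot}^{1/2})_{i\le k},\quad(\chi_i\abs{\cdot}^{-1/2})_{i\le k},\quad\abs{\cdot}^m,\dots,\abs{\cdot},\quad(\chi_i^{\pm1}\abs{\cdot}^{1/2})_{i>k}.
\]
Whenever the real part of this character is negative on a positive coroot, its value there is not an integer. So the rank one intertwining operators that make the character dominant are isomorphisms, and the principal series is $I_m(\lambda_m)_v$. Hence $V_v$ is a quotient of $\tau\rtimes\sigma$.
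\end{proof}

\subsection{An Euler product}
Let $\Lambda^S(\pi)$ be the quotient of $L$-values in Theorem \ref{thm formula}.

\begin{proposition}\label{prop euler}
Assume that $L(\pi,\frac12)\neq0$. Then $V(\pi)$ contains $\E^m(\pi)$, with multiplicity one. The projection $E^\circ$ of $E$ to $\E^m(\pi)$ satisfies
\[
\sprod{E^\circ(\Phi_1)}{E^\circ(\Phi_2)}=c\,\Lambda^S(\pi)\prod_{v\in S}J_v^\circ(\Phi_{1,v},\Phi_{2,v}).
\]
Here $c>0$ depends only on $F$, $m$, $n$ and $S$, and $J^\circ_v$ is a non-zero relative character of $\E^m(\pi)_v$ of the form $J_{\ell,\ell}$ that depends only on $\pi_v$.
\end{proposition}
\begin{proof}
We recall what is proved in \cite[\S\S4--5]{FGO}. Let $\kappa_j$ be the shuffle with $\kappa_j\lambda_m=\lambda_j$, let $w_m$ be the longest Weyl element attached to $Q_m$, and put $w_j=\kappa_jw_m$. The operators $M(\kappa_j,\lambda)$ are holomorphic at $\lambda_m$. There is a product $q(\lambda)$ of $m+1$ affine forms vanishing at $\lambda_m$ such that every $q(\lambda)M(w,\lambda)$ is holomorphic there. Its value $M_{-1}(w)$ is zero unless $w$ is one of the $w_j$. The limits $\E(\xi)$ of $q(\lambda)$ times the Eisenstein series span $\E^m(\pi)$. This space lies in $\VV$, is square-integrable, and is isomorphic to the Langlands quotient of $I_m(\lambda_m)$.

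By \eqref{eq factor} the image of $C_m$ is non-zero. Being semisimple, it is this Langlands quotient, so $V(\pi)$ contains a copy of it. The Langlands quotient occurs once in $I_0(-\lambda_0)$, and by Lemma \ref{lem inj} its only copy in $\VV$ is $\E^m(\pi)$. Consequently $E^\circ(\Phi)=\E(\xi)$ for any $\xi$ with $M_{-1}(w_m)\xi=C_m(\Phi)$.

Write $\doteq$ for equality up to a non-zero constant depending only on $F$, $m$, $n$ and $S$. We claim that
\begin{equation}\label{eq norm}
\sprod{\E(\xi)}{\E(\xi')}\doteq\sprod{\xi}{M_{-1}(w_m)\xi'}.
\end{equation}
Take the multi-residue in the second variable of the Maass--Selberg relation \cite[\S4]{Ar2}. It shows that the inner product of the truncated Eisenstein series of $(\xi,\lambda)$ with $\E(\xi')$ is
\[
\sum_{j=0}^m\sum_w\frac{e^{\sprod{w\lambda-\lambda_j}{T}}}{\theta_j(w\lambda-\lambda_j)}\sprod{M(w,\lambda)\xi}{M_{-1}(w_j)\xi'}.
\]
Here $w$ carries the Levi subgroup of $Q_m$ to that of $Q_j$, and $\theta_j$ is a constant times the product of the $m+1$ simple coroots of $Q_j$. Multiply by $q(\lambda)$ and let $\lambda\to\lambda_m$ along a fixed generic line. We obtain an exponential polynomial in $T$ that tends to $\sprod{\E(\xi)}{\E(\xi')}$, so this number is its term of exponent zero. That term comes only from $w=\kappa_j$. On our line $q(\lambda)/\theta_j(\kappa_j(\lambda-\lambda_m))$ is constant. By adjointness, $\sprod{M(\kappa_j,\lambda_m)\xi}{M_{-1}(w_j)\xi'}=\sprod{\xi}{M_{-1}(w_m)\xi'}$. This proves \eqref{eq norm}.

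Now factorize by means of Whittaker models, and put $r=\Res_{s=1}L^S(\pi,\wedge^2,s)$. Up to $\doteq$, the form $Z(\cdot,\frac12)$, the Petersson product of $\pi$ and the operator $M_{-1}(w_m)$ are the products of their local counterparts over $S$ with, respectively,
\[
\mathsf Z=rL^S(\pi,\tfrac12),\qquad\mathsf P=rL^S(\pi,\Sym^2,1),\qquad
\mathsf M=\frac{rL^S(\pi,\frac12)^2}{L^S(\pi,m+\frac12)L^S(\pi,m+\frac32)L^S(\pi,\wedge^2,2)}.
\]
The first is the Bump--Friedberg formula, see \cite[\S3]{LM}, and the second is in \cite{JS}. The third is the Gindikin--Karpelevich product of \cite[\S5]{FGO}, which telescopes. By \eqref{eq norm} the required inner product is $\doteq\mathsf Z^2/(\mathsf{PM})=\Lambda^S(\pi)$ times a product of local forms. Each of these is a scalar multiple of a form $J_{\ell,\ell}$. Since $\Lambda^S(\pi)>0$ by \cite{LR}, we may replace all the scalars by their absolute values.
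\end{proof}

\section{Comparison of relative trace formulas}\label{sec rtf}

\subsection{Regular orbits}
For $(x,y)$ in $X\times X$ or in $X'\times X'$, the reduced characteristic polynomial of $xy$ has the form
\[
(t-1)^{2m}\prod_{i=1}^n(t^2-u_it+1)^2.
\]
Let $\inv(x,y)=\prod_i(t-u_i)$. It is a point of the affine space $\cc$ of monic polynomials of degree $n$. Call it \emph{regular} if the $u_i$ are distinct and different from $\pm2$. Let $Y\subseteq X\times X$ and $Y'\subseteq X'\times X'$ be the sets of pairs with regular invariant.

\begin{lemma}\label{lem orbits}
The map $\inv$ is smooth on $Y$ and $Y'$, and the stabilizers there are semisimple and simply connected. Let $k$ be $F$ or $F_v$ and let $\zeta\in\cc(k)$ be regular.
\begin{enumerate}
\item The fiber of $Y(k)$ over $\zeta$ is a single $G(k)$-orbit.
\item The fiber of $Y'(k)$ is a single $G'(k)$-orbit if the roots of $\zeta$ lie in $(-2,2)$ at each place of $k$ that belongs to $R_\infty$. Otherwise it is empty.
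\end{enumerate}
\end{lemma}
\begin{proof}
Let $\inv(x,y)=\zeta$ and $E=k[t]/(\zeta)$. The operator $u=xy+yx$ is self-adjoint and commutes with $x$ and $y$. Write $W=W_0\perp W^\sharp$, where $W_0$ is the generalized eigenspace of $u$ for the eigenvalue $2$. On $W^\sharp$ the operator $xy-yx$ is invertible and anticommutes with $x$ and $y$. Hence $x=y=1$ on $W_0$, and $W^\sharp=W_1\oplus(xy-yx)W_1$, where $W_1$ is the $(-1)$-eigenspace of $x$.

The operator $u$ makes $W_1$ a Hermitian module of rank one over $D\otimes E$. The triple $(W,x,y)$ is determined by this module and by $W_0$. So the stabilizer is $\Res_{E/k}(D\otimes E)^1\times\UU(W_0)$, and by the classification of Hermitian modules a fiber contains at most one orbit. The same holds over $\bar k$. Smoothness follows, because $\inv$ is \'etale on the regular part of the family $(x_0,x_t)$ of \S\ref{sec local}, on which $u_i=t_i+t_i^{-1}$.

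At a place in $R_\infty$ the condition in (2) is necessary by compactness. For existence, let $u\in E$ be the class of $t$ and put $b=(2-u)/(2+u)$. Give $(D\otimes E)^2$ the form $\operatorname{tr}_{E/k}(\bar a_1a_1'+b\,\bar a_2a_2')$ and add the standard module $D^m$. Under our condition the result is positive definite at $R_\infty$, so it is isomorphic to $W$. The involutions whose $(-1)$-eigenspaces are the first summand and the diagonal of $(D\otimes E)^2$ have invariant $\zeta$.
\end{proof}

\subsection{The spectral identity}
For $v\in R$ we say that $\Psi_v\in C_c^\infty(Y(F_v))$ and $\Psi'_v\in C_c^\infty(Y'(F_v))$ \emph{match} if the measures $\Psi_v\,dx\,dy$ and $\Psi'_v\,dx\,dy$ have the same image under $\inv$. By Lemma \ref{lem orbits} every $\Psi'_v$ has a match.

At a real place, matching is preserved by the center of the enveloping algebra acting in the first variable. Indeed, the center acts on the image measures through algebraic differential operators on $\cc$, and these do not depend on the real form.

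Let $\psi$ be a character of $\HH^S$ with $\psi(z_w)\neq0$ for some fixed $w\notin S$. Set
\[
J_\psi(\Phi_1,\Phi_2)=\abs{\psi(z_w)}^{-2}\sprod{p_\psi\Theta_{z_w\Phi_1}}{\Theta_{z_w\Phi_2}},\qquad
J'_\psi(\Phi_1,\Phi_2)=\sprod{p_\psi\Theta'_{\Phi_1}}{\Theta'_{\Phi_2}}.
\]
In particular, $J_{\psi_\pi}(\Phi_1,\Phi_2)=\sprod{E(\Phi_1)}{E(\Phi_2)}$.

\begin{theorem}\label{thm compare}
Let $\Psi=\otimes_{v\in R}\Psi_v\otimes\Psi^R$ and $\Psi'=\otimes_{v\in R}\Psi'_v\otimes\Psi^R$, where $\Psi_v$ and $\Psi'_v$ match and $\Psi^R=\Phi_1^R\otimes\bar\Phi_2^R$. Then $J_\psi(\Psi)=J'_\psi(\Psi')$.
\end{theorem}
\begin{proof}
Let $\Xi$ be the product over $v\notin S$ of the unitary spherical duals. It is a compact space of characters of $\HH^S$. By Proposition \ref{prop L2} and the spectral theorem there is a finite complex measure $\mu$ on $\Xi$ such that
\[
\sprod{h\Theta_{z_w\Phi_1}}{\Theta_{z_w\Phi_2}}=\int_\Xi\psi'(h)\,d\mu(\psi'),\qquad h\in\HH^S.
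\]
Its total variation is at most $\|\Theta_{z_w\Phi_1}\|\,\|\Theta_{z_w\Phi_2}\|$. By the kernel theorem the construction extends continuously from $\Phi_1\otimes\bar\Phi_2$ to $\Psi$. The resulting measure $\mu_\Psi$ has mass $\abs{\psi(z_w)}^2J_\psi(\Psi)$ at $\psi$.

Suppose that $\Psi=\Phi_1\otimes\bar\Phi_2$ has regular support at $R$, and put $\Psi^h=hz_w\Phi_1\otimes\overline{z_w\Phi_2}$. Unfold the inner product. Only finitely many invariants occur, and all are regular. By Lemma \ref{lem orbits} each gives one rational orbit and one adelic orbit, whose stabilizer has Tamagawa number one. The unfolding is therefore absolutely convergent and gives
\[
\int_\Xi\psi'(h)\,d\mu_\Psi(\psi')=\sum_{\zeta\in\cc(F)\text{ regular}}\ \prod_vO_\zeta(\Psi_v^h),
\]
where $O_\zeta$ is the density at $\zeta$ of the image measure under $\inv$. By density and continuity this holds for every $\Psi$ as in the theorem.

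The same formula holds for $G'$, and the right hand sides for $\Psi$ and $\Psi'$ agree term by term. By the Stone--Weierstrass theorem $\mu_\Psi=\mu_{\Psi'}$. Comparing the masses at $\psi$ gives the result.
\end{proof}

\section{Local non-vanishing at finite places}\label{sec local}

In this section $F$ is a $p$-adic field with uniformizer $\varpi$, and $D$ is either quaternion algebra over $F$. We drop the primes from the notation and identify groups with their $F$-points.

Write $W=W_0\perp\bigoplus_{i=1}^n(e_iD\oplus f_iD)$ with hyperbolic pairs $e_i,f_i$. Let $x_0\in X$ interchange $e_i$ and $f_i$ and fix $W_0$, and let $H$ be its stabilizer. Let $P=M\ltimes U$ be the stabilizer of the flag defined by $e_1,\dots,e_n$. Then $\bar P=x_0Px_0$ is opposite to $P$, the set $PH$ is open, and
\[
M=(D^*)^n\times\UU(W_0).
\]
The reduced norms give a surjection $\nu:M\to\TT=(F^*)^n$ with kernel $M\cap H$. For a character $\chi$ of $\TT$ we have $I(\chi)=\Ind_P^G(\chi\circ\nu)$. For $t=\nu(d)$ put $x_t=x_0\cdot d$. Let $A=(F^*)^n$ be the split center of $M$. An element $t$ of $\TT$ or $A$ is \emph{deep} if all $\abs{t_i/t_{i+1}}$ and $\abs{t_n}$ are sufficiently small.

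\subsection{Invariant forms on induced representations}

\begin{lemma}\label{lem open}
Let $\chi$ be small. On the sections supported in $PH$, every non-zero $H$-invariant form on $I(\chi)$ is a non-zero multiple of integration over $(M\cap H)\bs H$. In particular, $I(\chi)$ has at most one irreducible quotient with an $H$-invariant form, and this form is unique up to a scalar.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Write $I(\chi)=\chi_1\circ\Nrd\rtimes I_1$ with $I_1=I(\chi_2,\dots,\chi_n)$, induced from the stabilizer $P_1$ of $L=e_1D$. We apply the geometric lemma in the form of \cite[\S4]{Off}. It attaches to each $P_1$-orbit in $X$ a representative $x$ and a parabolic subgroup $Q\subseteq P_1$ whose Levi subgroup $M_Q$ is normalized by $x$. The invariant forms on the corresponding subquotient of $I(\chi)$ are identified with the $(M_{Q,x},\delta_{Q_x}\delta_Q^{-1/2})$-equivariant forms on the Jacquet module of $\chi_1\circ\Nrd\otimes I_1$ along $Q$. For the open orbit these are the invariant forms on $I_1$. It thus suffices to exclude the other orbits. If $D$ is split we view $L$ as an isotropic plane.

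Suppose first that $L$ contains an eigenvector of $x$. If $xL=L$, then $M_{Q,x}$ contains the full linear group of an eigenspace of $x$ in $L$. On it $\delta_Q^{1/2}$ has exponent in $\frac12+\Z$, while $\delta_{Q_x}$ has integral exponent. If $xL\neq L$, then $D$ is split and $M_{Q,x}$ contains a factor $\GL_1$ of $M_Q$. On this factor both modulus characters have integral exponents, and the Jacquet module transforms by $\chi_1\abs{\cdot}^{-1/2}$. Either case forces $\Re\chi_1\in\frac12+\Z$, which is excluded.

In the only remaining non-open case, $L\oplus xL$ is isotropic. Then $M_Q$ has two factors $D^*$, and $M_{Q,x}$ contains their diagonal. On the diagonal $\delta_{Q_x}=\abs{\Nrd}^{2N-2}$ and $\delta_Q^{1/2}=\abs{\Nrd}^{2N-3}$. Hence a Jacquet module of $I_1$ must involve the character $(\chi_1^{-1}\abs{\cdot})\circ\Nrd$.

If $D$ is split, this puts a character with exponent in $(1,2)$ in the cuspidal support of $I_1$, whose exponents lie in $(-1,1)\cup\Z$. If $D$ is a division algebra, the exponent is in $(\frac12,\frac32)$, whereas those of $I_1$ lie in $(-\frac12,\frac12)\cup(\frac12+\Z)$. Both are impossible.
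\end{proof}

\subsection{Matching functions}
Choose an $x_0$-stable lattice in the Lie algebra of $G$ that is the sum of its intersections with the Lie algebras of $\bar U$, $M$ and $U$. Choose its $M$-part to be the sum of $n$ copies of a maximal order of $D$ and a lattice for $\UU(W_0)$. For large $k$, the exponential of $\varpi^k$ times this lattice is a compact open subgroup $\Gamma$ with an Iwahori factorization, and
\[
\Gamma=(\Gamma\cap P)(\Gamma\cap H),\qquad\nu(\Gamma\cap M)=\TT_k:=(1+\varpi^k\oo)^n.
\]
Fix one $k$ that works for both algebras. Let $\Phi_t$ be the multiple of the characteristic function of $x_t\cdot\Gamma$ that has integral one.

\begin{lemma}\label{lem match}
For deep $t$ the functions $\Phi_1\otimes\Phi_t$ attached to the two quaternion algebras have regular support and match.
\end{lemma}
\begin{proof}
Let $\zeta_j(g)$ be the $j$th elementary symmetric function of the roots of $\inv(x_0,x_0\cdot g)$. Write $t=\nu(ad_0)$, with $a\in A$ deep and $d_0$ in a fixed finite set. The image of $\Phi_1\otimes\Phi_t$ under $\inv$ is the image of the Haar probability measure of $\Gamma$ under $\gamma\mapsto(\zeta_j(ad_0\gamma))_j$.

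The function $\zeta_j$ is regular and $H$-bi-invariant. At $d\in M$ it is the $j$th elementary symmetric function of the $\nu(d)_i+\nu(d)_i^{-1}$. Expand it in spherical functions of finite-dimensional representations. Each spherical function has a non-zero extreme term on $A$. So all highest weights in the expansion are bounded by $(a_1\cdots a_j)^2$. It follows that
\[
(a_1\cdots a_j)^2\zeta_j(ag)
\]
is a polynomial in $a_1/a_2,\dots,a_{n-1}/a_n,a_n$. Its constant term $b_j(g)$ is right $H$-invariant, and it is left $U$-invariant because deep elements contract $U$. On $M$ we have $b_j(d)=(\nu(d)_1\cdots\nu(d)_j)^{-1}$.

Thus $\gamma\mapsto(b_j(d_0\gamma))_j$ is a submersion that takes Haar measure to the uniform measure on a coset of $\TT_k$. In an analytic family of submersions from a compact $p$-adic manifold, the image of a smooth measure is locally constant in the parameter. For deep $t$ our image measure is therefore the uniform probability measure on
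\[
\prod_{j=1}^n(t_1\cdots t_j)^{-1}(1+\varpi^k\oo).
\]
This does not depend on $D$. By the Newton polygon the roots satisfy $\abs{u_i}=\abs{t_i}^{-1}$ on this set, so it consists of regular points.
\end{proof}

\subsection{Asymptotics of relative characters}
A smooth function $\beta$ on $\TT$ is \emph{finite} if its translates span a finite-dimensional space. It is then a finite sum $\sum_\eta\beta[\eta]$ of generalized eigenfunctions. The characters $\eta$ with $\beta[\eta]\neq0$ are its \emph{exponents}. We regard $\delta_P$ as a character of $\TT$; it is the same for both algebras.

\begin{proposition}\label{prop asymp}
Let $J=J_{\ell,\ell'}$ be a relative character of an irreducible unitary representation $\sigma$. There is a finite function $\beta$ on $\TT$ such that for deep $t$
\[
J(\Phi_1,\Phi_t)=\delta_P^{1/2}(t)\int_{\TT_k}\beta(tt')\,dt',
\]
where $\TT_k$ has volume one, and such that the following hold.
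\begin{enumerate}
\item If $\eta$ is an exponent of $\beta$, then $\sigma$ is a quotient of $I(\eta^{-1})$.
\item If $\ell=\ell'\neq0$ and $\sigma$ is a quotient of $I(\chi)$ with $\chi$ small, then $\beta\neq0$. Its exponents are obtained from $\chi$ by permuting and inverting entries.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $r_P$ for the Jacquet functor and for the projection onto it. By \cite{Lag,Del}, an $H$-invariant form $\ell$ has a constant term $\ell_P$. This is an $M\cap H$-invariant form on $r_P\sigma$ such that, for each $\varphi\in\sigma$,
\[
\ell(\sigma(a)\varphi)=\delta_P^{1/2}(a)\,\ell_P(a\,r_P\varphi)\quad\text{for deep }a\in A.
\]
In the same way $\bar\ell$ has a constant term on $r_{\bar P}\bar\sigma$. It factors through the $M\cap H$-coinvariants, which are finite-dimensional. By Casselman's pairing it is therefore an $M\cap H$-fixed vector $y_0\in r_P\sigma$. Define $\beta(\nu(d))=\ell'_P(d\,y_0)$.

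We have $J(\Phi_1,\Phi_{\nu(d)})=\ell'(\sigma(d)\varphi_0)$, where $\varphi_0=\ell^*\Phi_1$. Let $\varphi\in\sigma^\Gamma$ and let $a$ be deep. The vector $\sigma(a^{-1})\varphi$ is fixed by $\Gamma\cap P$, and $\Gamma=(\Gamma\cap H)(\Gamma\cap P)$. Hence
\[
\sprod{\sigma(a)\varphi_0}{\varphi}=\overline{\ell(\sigma(a^{-1})\varphi)}.
\]
Comparing the asymptotics of the two sides and using Jacquet's lemma, we see that $r_P\varphi_0$ is the average of $y_0$ over $\Gamma\cap M$. This gives the formula for $J$.

If $\eta$ is an exponent of $\beta$, then the $M$-span of $y_0$ contains an eigenvector $y$ with character $\eta\circ\nu$. By second adjointness $y$ gives a surjection $p:\Ind_{\bar P}^G(\eta\circ\nu)\to\sigma$. Conjugation by $x_0\in H$ identifies its source with $I(\eta^{-1})$. This proves (1).

We claim that if $\ell\neq0$, then $\ell_P(y)\ne0$ for every eigenvector $y\in r_P\sigma$ whose character is $\eta\circ\nu$ with $\eta$ small. Up to a scalar $y=r_P\,p(f)$, where $f$ is the section supported on $\bar P\Gamma$ and equal to one on $\Gamma$. For deep $a$, the translate of $f$ by $a$ is supported in a small neighborhood of the identity coset in the open orbit $\bar P\bs\bar PH$. Its restriction to $H$ is constant on its support. By Lemma \ref{lem open}, $\ell(\sigma(a)p(f))\ne0$, and the claim follows.

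Now assume the hypotheses of (2). Then $\bar\sigma$ is a quotient of $I(\bar\chi)$, so $r_{\bar P}\bar\sigma$ contains the character $\bar\chi\circ\nu$. The claim, applied to $\bar\sigma$ and $\bar P$, gives $y_0\neq0$. The $M$-span of $y_0$ therefore contains an eigenvector $y$. Comparing cuspidal supports, the character of any such $y$ is obtained from $\chi$ by permuting and inverting entries, and so it is small. By the claim $\ell_P(y)\ne0$, and hence $\beta\ne0$.
\end{proof}

\section{Periods on the inner form}\label{sec periods}

We return to the global setting.

\subsection{A finiteness lemma}

\begin{lemma}\label{lem finite}
Fix a character $\psi$ of $\HH^S$ and a level. Only finitely many irreducible summands of $L^2([G'])$ have vectors of this level on which $\HH^S$ acts by $\psi$.
\end{lemma}
\begin{proof}
It suffices to show that only finitely many infinitesimal characters occur. The doubling method \cite{Kak} gives a functional equation
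\[
L^S(\Pi,s)=\prod_{v\in S}\gamma(\Pi_v,s)\cdot L^S(\Pi,1-s)
\]
for the standard $L$-function. At a finite place $\gamma(\Pi_v,s)$ is a rational function of $q_v^{-s}$. At an archimedean place it is the Artin factor of the Langlands parameter. Let $\gamma_\infty$ be the product of the archimedean factors. Then $\gamma_\infty(s)/\gamma_\infty(s+2)$ is a constant times
\[
B_\Pi(s)=\prod_\mu(s+\mu)(s+\mu+1),
\]
where $\mu$ runs over the eigenvalues of the infinitesimal character in the standard representation, for all embeddings of $F$.

If $\Pi_1$ and $\Pi_2$ have the same $\psi$, then $B_{\Pi_1}/B_{\Pi_2}$ is a product of rational functions of the $q_v^{-s}$. A rational function of $s$ of this form is constant. So $\psi$ determines the multiset of the $\mu$, and this leaves finitely many infinitesimal characters.
\end{proof}

\subsection{Separation of the ramified components}\label{ss separate}
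Let $v\in R_\infty$. By the Cartan--Helgason theorem, $L^2(X'(F_v))$ is the multiplicity free sum of the representations $\tau$ with highest weights $(\mu_1,\mu_1,\dots,\mu_n,\mu_n,0^{(m)})$. Their relative characters $J_\tau$ are real analytic functions with distinct infinitesimal characters. They are therefore linearly independent on $Y'(F_v)$.

The representation $I_m(\lambda_m)_v$ has the infinitesimal character of $\tau$ if and only if $\pi_v$ is $m$-regular with weights
\begin{equation}\label{eq weights}
k_i=2\mu_i+2N-4i+4.
\end{equation}
Indeed, the equality means that $\pi_v$ has infinitesimal character $(\pm\frac{k_i-1}2)_i$. A generic unitary representation of $\GL_{2n}(\R)$ is induced from characters and discrete series with exponents in $(-\frac12,\frac12)$, and only one such representation has this infinitesimal character.

Suppose that $\sigma=\otimes_{v\in R}\sigma_v$ is irreducible and unitary, and that each $\sigma_v$ has a non-zero invariant form $\ell$ that is unique up to a scalar. Write $J_{\sigma_v}=J_{\ell,\ell}$. The contribution to $J'_\psi$ of the $\Pi$ with $\Pi_R\simeq\sigma$ then has the form
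\begin{equation}\label{eq isotypic}
\prod_{v\in R}J_{\sigma_v}\cdot B_\sigma,
\end{equation}
where $B_\sigma$ is a positive semidefinite form on test functions away from $R$. If $B_\sigma\neq0$ then one of these $\Pi$ has a non-zero period. Conversely, if one of them has a non-zero period, then $B_\sigma\neq0$ after enlarging $S$.

Now let $\pi$ be of symplectic type and unramified at $R_f$, and take $\psi=\psi_\pi$. If $V(\pi)\ne0$, then by Proposition \ref{prop res} and Lemma \ref{lem Vv}
\[
J_\psi=\prod_{v\in R_f}J_v\cdot J^{R_f},
\]
where $J_v$ is the relative character of $V_v$ defined by $C_{0,v}$. If $\pi_v$ is $m$-regular for all $v\in R_\infty$, then in the same way $J^{R_f}=\prod_{v\in R_\infty}J_v\cdot J^R$ with $J^R\neq0$.

Choose a small character $\eta_v$ for each $v\in R_f$. Let $\sigma_v$ be the irreducible unitary quotient of $I'(\eta_v^{-1})$ that has an invariant form, if there is one. It is unique by Lemma \ref{lem open}. Put $\sigma_f=\otimes_{v\in R_f}\sigma_v$, and let $\beta_v$ and $\beta'_v$ be the functions that Proposition \ref{prop asymp} attaches to $J_v$ and $J_{\sigma_v}$.

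\begin{proposition}\label{prop master}
For matching $\Psi_\infty$ and $\Psi'_\infty$ at the places of $R_\infty$,
\begin{equation}\label{eq master}
\prod_{v\in R_f}\beta'_v[\eta_v]\cdot\sum_\tau J_\tau(\Psi'_\infty)B_{\sigma_f\otimes\tau}(\Psi^R)=\prod_{v\in R_f}\beta_v[\eta_v]\cdot J^{R_f}(\Psi_\infty\otimes\Psi^R).
\end{equation}
The sum is over representations of $\prod_{v\in R_\infty}G'(F_v)$, and it is finite for each $\Psi^R$. The left hand side is read as zero if some $\sigma_v$ does not exist, and the right hand side is read as zero if $V(\pi)=0$. Only a $\tau$ with the infinitesimal character of $I_m(\lambda_m)$ can give a non-zero term on the left.
\end{proposition}
\begin{proof}
Apply Theorem \ref{thm compare} with the functions $\Phi_1\otimes\Phi_{t_v}$ of Lemma \ref{lem match} at $v\in R_f$. Their level does not depend on $t=(t_v)$. By Lemma \ref{lem finite} only finitely many $\Pi$ contribute. The local spaces of invariant forms are finite-dimensional \cite{Del}, so $J'_\psi$ is a finite sum of products of local relative characters at $R$.

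By Proposition \ref{prop asymp}, for deep $t$ both sides are $\delta_P^{1/2}(t)$ times a finite function. These two finite functions are then equal. Take their $\eta$-components. Since $\eta_v$ is unramified, averaging over $\TT_k$ does not affect them. By Proposition \ref{prop asymp}(1), only the $\Pi$ with $\Pi_v\simeq\sigma_v$ for all $v\in R_f$ contribute on the side of $G'$. This gives \eqref{eq master}.

The right hand side is an eigendistribution for the center of the enveloping algebra, and the center preserves matching. The last assertion therefore follows from the linear independence of the $J_\tau$.
\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem \ref{thm main}]
Let $\Pi$ be a transfer with a non-zero period. By Lemma \ref{lem open} we may take $\sigma=\Pi_R$ in \eqref{eq isotypic}, and we choose $S$ so large that $B_{\Pi_R}\neq0$. For $v\in R_f$ let $\eta_v$ be an exponent of the function attached to $J_{\Pi_v}$. By Proposition \ref{prop asymp} it exists and is small, and $\sigma_v=\Pi_v$. By the linear independence of the $J_\tau$, the left hand side of \eqref{eq master} is not identically zero. Hence $V(\pi)\ne0$, and $L(\pi,m+\frac12)\neq0$ by Proposition \ref{prop res}. The last assertion of Proposition \ref{prop master} shows that for $v\in R_\infty$ the representation $\pi_v$ is $m$-regular, with weights given by \eqref{eq weights}.
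\end{proof}

\subsection{Local non-vanishing at real places}

\begin{lemma}\label{lem real}
Let $\pi_v$ be an $m$-regular representation of $\GL_{2n}(\R)$. There are matching functions $\Psi_v$ and $\Psi'_v$ such that $J_v(\Psi_v)\neq0$.
\end{lemma}
\begin{proof}
Up to a scalar $J_v$ depends only on $\pi_v$, so we are free to change the global data. Let $F$ be real quadratic and let $D$ be ramified exactly at the two real places. Let $\tau$ correspond to $\pi_v$ under \eqref{eq weights}. Fix finite places $w_1\neq w_2$ in $S$ and a place $w\notin S$. We build a test function $\Phi$ on $X'(\A)$.

At both real places take a non-zero function of type $\tau$. At $w_1$ choose a supercuspidal representation $\rho$ of $\GL_{2n}(F_{w_1})$ with symplectic parameter. It has a Shalika model \cite{JNQ}. Let $\mathfrak s$ be the Bernstein block of $(\GL_{2n}\times\GL_1^m,\rho\otimes\triv)$. The map $C_{0,w_1}$ attached to $\rho$ is non-zero, so we can take $\Phi_{w_1}\neq0$ in the block $\mathfrak s$. At $w$ we have $z_w\Phi_w\ne0$, as one sees by applying $C_{0,w}$ for a tempered unramified representation with symplectic parameter. Take non-zero functions at the other places of $S$. Finally, let $\Phi_{w_2}$ be the characteristic function of a small neighborhood of the base point. At a suitable point the series $\Theta'_{z_w\Phi}$ then has exactly one non-zero term.

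Hence $p_\psi\Theta'_{z_w\Phi}\neq0$ for some $\psi$. In particular $\psi(z_w)\neq0$, and $B_{\tau\otimes\tau}(\Psi^R)>0$ for $\Psi^R=\Phi^R\otimes\bar\Phi^R$. By Lemma \ref{lem finite} and the linear independence of spherical functions, $J'_\psi(\Psi'_\infty\otimes\Psi^R)\neq0$ for some factorizable $\Psi'_\infty$ with regular support. By Theorem \ref{thm compare}, a matching function satisfies
\begin{equation}\label{eq nonzero}
J_\psi(\Psi_\infty\otimes\Psi^R)\ne0.
\end{equation}

Thus $p_\psi\Theta_\XX\ne0$ for some cuspidal datum $\XX$ of $G$ and some test function with finite part $\Phi^R$. By Lemma \ref{lem data} the Levi subgroup of $\XX$ is a product of general linear groups. Since $\Phi_{w_1}$ lies in $\mathfrak s$, one of them has size at least $2n$. So $\XX=\XX(\pi')$ with $\pi'$ of symplectic type, and $\psi=\psi_{\pi'}$ by \eqref{eq closed}.

Proposition \ref{prop master} for $\pi'$ shows that both real components of $\pi'$ are $m$-regular with the weights \eqref{eq weights}. They are therefore isomorphic to $\pi_v$. So $J_\psi$ has the factor $J_v$ at each real place, and \eqref{eq nonzero} proves the lemma.
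\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of $(2)\Rightarrow(1)$ in Theorem \ref{thm main}]
By Proposition \ref{prop res} we have $V(\pi)\neq0$. For $v\in R_f$, Lemma \ref{lem Vv} and Proposition \ref{prop asymp}(2) provide an exponent $\eta_v$ of $\beta_v$. It is small, and $\pi_v$ is induced from its entries and their inverses. By Lemma \ref{lem real} the right hand side of \eqref{eq master} is not identically zero. Hence all the $\sigma_v$ exist and $B_{\sigma_f\otimes\tau}\ne0$ for some $\tau$. This gives a transfer of $\pi$ with a non-zero period.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm formula}]
We keep the notation of the previous proof and put $\sigma=\sigma_f\otimes\tau$. By Proposition \ref{prop euler}, $\E^m(\pi)$ is a summand of $V(\pi)$, and it has the component $V_v$ at each $v\in R$. So $J_v$ and $J_v^\circ$ are proportional for $v\in R$, and we normalize $J_v=J_v^\circ$. The part of $J^R$ that belongs to this summand is then
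\[
c\,\Lambda^S(\pi)\prod_{v\in S\setminus R}J_v^\circ .
\]

Only one $\tau$ occurs in \eqref{eq master}, which is thus an equality of non-zero pure tensors. Consequently there are non-zero constants $c_v$ such that $\beta_v[\eta_v]=c_v\beta'_v[\eta_v]$ for $v\in R_f$, and $J_v(\Psi_v)=c_vJ_{\sigma_v}(\Psi'_v)$ for matching functions at $v\in R_\infty$. These relations are local, so $c_v$ depends only on local data. Moreover
\[
B_\sigma=\prod_{v\in R}c_v\cdot J^R.
\]
Both forms are positive, so we may replace each $c_v$ by $\abs{c_v}$ in this identity.

By \eqref{eq isotypic}, the projections of the theta series $\Theta'_\Phi$ to the $(\psi_\pi,\sigma)$-isotypic space therefore generate a representation isomorphic to $\sigma\otimes\bigotimes_{v\notin R}V_v$. Let $\Pi$ be its summand that corresponds to $\E^m(\pi)$. It is a transfer of $\pi$, and the relative character of $\P_{H'}|_\Pi$ equals
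\[
c\,\Lambda^S(\pi)\prod_{v\in R}\abs{c_v}J_{\sigma_v}\prod_{v\in S\setminus R}J^\circ_v .
\]
Write the factor at $v$ as $J_{\ell_v,\ell_v}$. A relative character $J_{\ell,\ell}$ determines $\ell\otimes\bar\ell$. This gives the stated formula, with $c_S=c\prod_{v\notin S}\operatorname{vol}(X(\oo_v))^{-2}$.
\end{proof}

\end{document}
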